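\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\FS}{\mathcal{FS}_N}
\newcommand{\FSbar}{\overline{\mathcal{FS}}_N}
\newcommand{\EL}{\mathcal{EL}_N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\Ret}{\mathrm{Ret}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defn-rem}[thm]{Definition-Remark}
\newtheorem{convention-defn}[thm]{Convention-Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Ending laminations for free groups]{Ending laminations for free groups and the boundary of the free splitting complex}
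\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N\geq 2$ the Gromov boundary of the free splitting complex of $F_N$ is shown to be equivariantly homeomorphic to a space of algebraic laminations: those which are recurrent, are carried by no proper free factor, and consist of limits of primitive elements. This is an analogue for $\Out(F_N)$ of Klarreich's theorem on the curve complex. We also characterize the sequences of splittings which converge to a given boundary point, and we compute distances and Gromov products, up to uniform constants, in terms of return words.
\end{abstract}

\maketitle

\section{Introduction}

The curve complex of a closed hyperbolic surface is Gromov hyperbolic \cite{MM}, and Klarreich \cite{Kl} identified its boundary with the space of \emph{ending laminations}, i.e. of minimal filling geodesic laminations. Transverse measures play no role in the final statement: a sequence of curves converges to the boundary point given by a lamination exactly when every leaf is a limit of these curves, see \cite{Ha1}. The stable laminations of pseudo-Anosov homeomorphisms are the basic examples.

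\smallskip

For a free group $F_N$ of rank $N\geq 2$, the counterpart of a geodesic lamination is an \emph{algebraic lamination}, a closed invariant set of pairs of points of $\partial F_N$. (Precise definitions are given in section \ref{background}.) Such laminations arise from $\mathbb R$-trees, from currents and from train tracks. For an atoroidal fully irreducible automorphism, Kapovich and Lustig \cite{KL} showed that the three sources are governed by a single object. The Bestvina--Feighn--Handel lamination \cite{BFH1} lies in the support of the limit current, it is the only minimal sublamination of the dual lamination of the limit tree, and it yields all of the latter once diagonal leaves are added. Coulbois, Hilion and Reynolds \cite{CHR} found the same structure for all free indecomposable trees. One is led to ask for the general class of ``ending laminations'' to which these examples belong, and for a hyperbolic complex of which it is the boundary.

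\smallskip

We answer this with the \emph{free splitting complex} $\FS$, also known as the sphere complex, which is hyperbolic by a theorem of Handel and Mosher \cite{HM1}. The boundaries of two of its coarse quotients are known to be spaces of equivalence classes of $\mathbb R$-trees: see Bestvina--Reynolds \cite{BR} and Hamenst\"adt \cite{Ha2} for the free factor complex, and Horbez \cite{Ho} for the cyclic splitting complex. For $\FS$ itself, a description by classes of trees is stated in the preprint \cite{Ha2}, and Bestvina, Feighn and Reynolds have announced a description in lectures \cite{Fe}. We know of no published version of either, and we use neither. The closest published result is \cite[Theorem 1.2]{HM2}, which matches the countably many fixed points of loxodromic elements with the filling attracting laminations.

\begin{defn}\label{ending}
An algebraic lamination $L\subset\partial^2F_N$ is an \emph{ending lamination} if:
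\begin{enumerate}
\item[(E1)] every leaf of $L$ is a limit of axes of primitive elements;
\item[(E2)] $L$ is \emph{recurrent}: it has a leaf both of whose half-leaves are dense;
\item[(E3)] $L$ \emph{fills}: it is not carried by any proper free factor.
\end{enumerate}
\end{defn}

For laminations $L_n$ and $L$ we write $L_n\rightsquigarrow L$ if every open subset of $\partial^2F_N$ which meets $L$ meets $L_n$ for all large $n$. We give the set $\EL$ of ending laminations the topology with this notion of convergence, as one does for surfaces. A vertex $T$ of $\FS$ is a simplicial tree, and its dual lamination $L^2(T)$ is simply the set of lines carried by its vertex stabilizers.

Our main result is the following.

\begin{thm}\label{main}
For every $N\geq 2$ there is an $\Out(F_N)$-equivariant homeomorphism
$$\Theta:\EL\longrightarrow\partial\FS .$$
A sequence of vertices $T_n$ of $\FS$ converges to $\Theta(L)$ if and only if $L^2(T_n)\rightsquigarrow L$.
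\end{thm}

No equivalence relation is involved: each boundary point is one lamination. In contrast to the surface case, this lamination need not be minimal, and distinct ending laminations can carry exactly the same currents (Example \ref{currents}).

\smallskip

The second result recovers the metric from the laminations. Fix a basis of $F_N$. For reduced words $u,w$ write $u\prec w$ if $w$ contains two non-overlapping copies of $u^{\pm1}$ and if the ``return words'' between the copies of $u^{\pm1}$ in $w$ lie in no common proper free factor (Definition \ref{prec}). The \emph{level} $\lev(w)$ is the largest $k$ for which there is a chain $u_0\prec\dots\prec u_k=w$. For a vertex $x$ put $L_x=L^2(x)$, and for a boundary point $x$ put $L_x=\Theta^{-1}(x)$. Let $\lev(x,y)\in[0,\infty]$ be the supremum of the levels of the words which occur both in a leaf of $L_x$ and in a leaf of $L_y$.

\begin{thm}\label{formula}
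There is a constant $c$, depending only on $N$, such that any two vertices or boundary points $x,y$ of $\FS$ satisfy
$$\lev(x,y)-c\ \leq\ (x|y)_o\ \leq\ c\cdot\lev(x,y)+c .$$
Here $o$ is any one-edge collapse of the Cayley tree of the basis. In particular, $d(o,T)$ is comparable to the largest level of a word carried by a vertex group of $T$.
\end{thm}

The next statement makes no reference to $\FS$. It is what remains in general of the minimality and uniqueness properties in \cite[Theorem 1.2]{KL}.

\begin{cor}\label{structure}
(1) Every proper sublamination of an ending lamination is contained in $L^2(T)$ for some free splitting $T$.

\smallskip\noindent
(2) A Hausdorff limit of primitive conjugacy classes contains at most one recurrent filling lamination.
\end{cor}

Part (2) follows at once from Theorem \ref{main}. Let $g_n$ be the primitive elements, and let $T_n$ be a vertex of $\FS$ in which $g_n$ is elliptic. Any recurrent filling $L$ contained in the limit is an ending lamination with $L^2(T_n)\rightsquigarrow L$, so that $L=\Theta^{-1}(\lim T_n)$.

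\smallskip

The proofs use neither the boundary of Outer space nor currents. For a word $w$ we study the set $\cC(w)$ of splittings which have a vertex group that carries $w$. We show that these sets behave like shadows in $\FS$, at a distance from $o$ comparable to $\lev(w)$. Apart from classical facts, the only result quoted is that $\FS$ is hyperbolic and fold paths are quasi-geodesics.

\medskip\noindent
{\em Origin of the methods:}
Steps 3 and 4 prove a relative of the Two Over All theorems of Handel and Mosher \cite{HM3,HM4}. The idea of following a growing free factor along a fold path comes from there; we give a complete proof of the version we need. Steps 1 and 5 are modelled on the nesting argument of \cite{MM}. Return words are a standard tool of symbolic dynamics \cite{Du}, and the closure of the set of primitive axes appears in Minsky's work on primitive stability \cite{Mi}.

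\bigskip\noindent
\underline{Organisation of the paper:}
\begin{itemize}
\item In \S\ref{background} we fix the terminology and define the relation $\prec$.
\item In \S\ref{folding} we collect what is needed about folds, and we describe recurrent filling laminations by infinite $\prec$-chains.
\item In \S\ref{steps12} we show that $\cC(w)$ looks small from $o$ if $w$ has high level.
\item In \S\ref{steps34} we show that a splitting far from $o$ carries a word of high level.
\item In \S\ref{steps57} we show that the sets $\cC(w)$ are nested like shadows, and we prove the results stated above.
\item In \S\ref{discussion} we compare ending laminations with attracting laminations and with currents.
\end{itemize}

\section{Terminology and background}\label{background}

We write $F=F_N$. A \emph{constant} is a positive integer which depends only on $N$. The trivial subgroup counts as a proper free factor, and a subgroup \emph{fills} if it lies in no proper free factor. By the Kurosh theorem, the intersection of two free factors is a free factor of each. Hence every subgroup lies in a smallest free factor, and a proper inclusion of free factors increases the rank.

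\subsection{Words and laminations}

Fix a basis of $F$, with rose $R$ and Cayley tree $\wt R$. A \emph{segment} $u$ is an unoriented arc between two distinct vertices of $\wt R$, and $|u|$ is its length. An $F$-orbit of segments is the same as a non-trivial reduced word up to inversion, and we say \emph{word} when only the orbit matters. We write $u\leq w$, and say that $u$ \emph{occurs} in $w$, if $gu\subset w$ for some $g\in F$.

The elements of $\partial^2F=\{(X,Y)\in\partial F\times\partial F\mid X\neq Y\}$ are viewed as lines in $\wt R$. A \emph{lamination} is a non-empty closed subset $L\subset\partial^2F$ which is invariant under $F$ and under the flip \cite{CHL}. It is determined by its \emph{language} $\cL(L)$, the set of words that occur in its leaves. Condition (E2) means that there is a leaf $\ell$ such that every word of $\cL(L)$ occurs in every ray of $\ell$. Thus $L$ is the closure of a birecurrent line, a property independent of the basis \cite[\S3.1]{BFH2}. The topology of $\EL$ is generated by the sets
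$$O(u)=\{L\in\EL\mid u\in\cL(L)\}.$$

For a non-trivial free factor $A$, let $\wt R_A\subset\wt R$ be the minimal $A$-invariant subtree, i.e. the union of the lines with both ends in $\partial A$. The \emph{core graph} $\Gamma_A=\wt R_A/A$ immerses into $R$. We say that $A$ \emph{carries} a word or a line if some translate of it lies in $\wt R_A$, or equivalently if it can be read along an immersed path in $\Gamma_A$. It carries $L$ if it carries all leaves. Since $\Gamma_A$ is finite, this is the same as carrying all words of $\cL(L)$.

\begin{rem}\label{tame}
Condition (E1) holds if and only if each word of $\cL(L)$ is carried by some proper free factor. Indeed, a primitive element generates a proper free factor. Conversely, a word $w$ carried by a proper free factor $A$ occurs on the axis of some $a\in A$. If $b$ is a basis element of a complement of $A$, then $a^nb$ is primitive, and $w$ occurs on its axis for large $n$.
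\end{rem}

\subsection{The free splitting complex}

An \emph{$F$-tree} is a simplicial tree on which $F$ acts without inversions, with trivial edge stabilizers and without global fixed point. It need not be minimal, but it contains a unique minimal invariant subtree. Its vertex stabilizers are proper free factors.

We work with the $1$-skeleton of $\FS$. Its vertices are the minimal $F$-trees with one orbit of edges, up to isomorphism. Two of them are adjacent if they are the two collapses of a minimal $F$-tree with two orbits of edges. The group $\Out(F)$ acts on the left, so that the vertex stabilizers of $\varphi T$ are the $\varphi$-images of those of $T$.

For an $F$-tree $S$, let $\pi(S)$ be the set of vertices of $\FS$ obtained from the minimal subtree of $S$ by collapsing all edge orbits but one. It has diameter at most $1$. If an $F$-tree $S'$ is a collapse of $S$, then $\pi(S')\subset\pi(S)$. We put $d(S,S')=\diam(\pi(S)\cup\pi(S'))$ for any two $F$-trees. This extends the metric of $\FS$ and satisfies the triangle inequality.

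Fix $o\in\pi(\wt R)$. Let $\FSbar$ be the union of the discrete set of vertices with $\partial\FS$. Gromov products $(x|y)$ are based at $o$, and are extended to $\FSbar$ as the supremum of $\liminf (S_n|T_n)$ over sequences of vertices $S_n\to x$, $T_n\to y$. By hyperbolicity \cite{HM1} there is a constant $\delta$ with the following standard properties, where $[S,T]$ is the vertex set of any geodesic.
\begin{enumerate}
\item[(H1)] $(S|T)\geq d(o,[S,T])-\delta$.
\item[(H2)] Any $U\in[o,S]$ with $d(o,U)\leq(S|T)$ lies within $\delta$ of $[o,T]$.
\item[(H3)] Let $x,y\in\FSbar$, and let $r\leq (x|y)-\delta$ be finite. Then there are a vertex $S$ and neighborhoods of $x$ and of $y$ all of whose vertices $T$ satisfy $(S|T)\geq r$.
\end{enumerate}

\begin{defn-rem}
A vertex $T$ of $\FS$ \emph{carries} a word $w$ if one of its vertex stabilizers does, i.e. if $w\in\cL(L^2(T))$. We denote by $\cC(w)$ the set of all such $T$. It is non-empty if and only if some proper free factor carries $w$, and $u\leq w$ implies $\cC(w)\subset\cC(u)$. The condition $L^2(T_n)\rightsquigarrow L$ says that for each $w\in\cL(L)$ one has $T_n\in\cC(w)$ for all large $n$.
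\end{defn-rem}

\subsection{Return groups and levels}

\begin{defn}\label{prec}
For segments $u,w$ the \emph{return group} $\Ret(u,w)$ is generated by all $g\in F$ such that $u\cup gu$ lies in some translate of $w$. We write $u\prec w$ if $\Ret(u,w)$ fills and $w$ contains two edge-disjoint translates of $u$. We write $u\prec_k w$ if there is a chain $u=u_0\prec\dots\prec u_k=w$, and $\lev(w)$ is the largest $k\geq0$ for which such a chain exists.
\end{defn}

The relation $\prec$ depends only on the words $u$ and $w$. If $u'\leq u\prec w\leq w'$, then $u'\prec w'$; in particular $\prec$ is transitive. If $u\prec_kw$, then $w$ contains $2^k$ edge-disjoint translates of $u$. We fix a constant $q$ with
$$2^{q-1}\geq 20N .$$

\begin{lem}\label{pieces}
Let $u\prec_q w$, and let $w$ occur in a reduced concatenation of at most $20N$ words. Then $u$ occurs in one of these words which has length $\geq2$.
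\end{lem}

\begin{proof}
Let $u\prec u'\prec_{q-1}w$, so that $|u'|\geq 2$. There are $2^{q-1}$ edge-disjoint copies of $u'$ and fewer than $20N$ concatenation points. Hence some copy has no such point in its interior.
\end{proof}

\section{Folding technology}\label{folding}

This section contains mostly standard material, put in the form used later. We let $R'$ be the rose of an arbitrary basis of $F$. Outside this section and Step 2 we always have $R'=R$.

\subsection{Graphs and fold paths}

\begin{convention-defn}
(a) A \emph{graph over $R'$} is a finite graph $G$ with a map to $R'$ which sends edges to edges. A path in $G$ is \emph{legal} if its image is reduced. We always require every vertex to be an interior point of a legal path.

\smallskip\noindent
(b) The \emph{branches} of $G$ are the arcs into which it is cut by its vertices of valence $\geq3$; a circle is cut at one chosen vertex. Branches are legal, and a connected $G$ of rank $\leq N$ has at most $3N$ of them. A graph over $R$ \emph{displays} a word if this word occurs along a single branch.

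\smallskip\noindent
(c) The graph $G$ is \emph{marked} if $G\to R'$ is a homotopy equivalence. The universal cover $\wt G$ is then an $F$-tree with boundary $\partial F$, which maps equivariantly to $\wt R'$. We write $G$ for $\wt G$ inside $\pi(\cdot)$ and $d(\cdot,\cdot)$.
\end{convention-defn}

\begin{lem}\label{cover}
Let $G$ be a graph over $R$ which is covered by at most $5N$ legal paths. If $G$ displays $w$ and $u\prec_qw$, then $u$ occurs along one of these paths which has length $\geq2$.
\end{lem}

\begin{proof}
Cut the branch along which $w$ occurs at the endpoints of the paths. This gives at most $10N+1$ pieces. A path which crosses an edge of a piece crosses the whole piece, so Lemma \ref{pieces} applies.
\end{proof}

By Stallings \cite{St}, the map from a marked graph $G_0$ to $R'$ factors as a \emph{fold path}
$$G_0\to G_1\to\dots\to G_m=R' .$$
Each map identifies two edges with the same initial vertex and distinct terminal vertices, and each $G_t$ is a marked graph over $R'$. Under the lift $p_t:\wt G_t\to\wt G_{t+1}$, an edge has either one preimage, or two preimages which share a vertex. The graph obtained by folding only the first halves of the two edges collapses to both $G_t$ and $G_{t+1}$, so that
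\begin{equation}\label{onefold}
d(G_t,G_{t+1})\leq1 .
\end{equation}

Fold paths are uniform reparametrized quasi-geodesics in $\FS$. This is due to Handel and Mosher \cite{HM1}. For maps with two gates at each vertex, as used here, see \cite[Theorem A.12]{BF} or \cite[\S2.1]{Ho}. By stability of quasi-geodesics it gives:

\begin{thm}[\cite{HM1,BF}]\label{quasigeodesic}
There is a constant $\kappa$ such that, for every fold path $G_0\to\dots\to G_m$ and all vertices $S,T$ with $d(S,G_0)\leq1$ and $d(T,G_m)\leq1$, the Hausdorff distance between $\bigcup_t\pi(G_t)$ and $[S,T]$ is at most $\kappa$.
\end{thm}

\subsection{Standard paths}

For a vertex $S$ of $\FS$, let $\Gamma_S$ be the disjoint union of the core graphs over $R'$ of its vertex groups, one for each orbit of vertices. The next lemma is close to a result of Puder \cite{Pu}.

\begin{lem}\label{model}
One can attach an edge $e$ to $\Gamma_S$, and extend the immersion of $\Gamma_S$ to a homotopy equivalence $f:\Gamma_S\cup e\to R'$, such that $f(e)$ is a vertex or a single edge, and collapsing the lifts of $\Gamma_S$ in the universal cover gives $S$.
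\end{lem}

\begin{proof}
Blow up each vertex of $S$ equivariantly to the minimal subtree in $\wt R'$ of its stabilizer. This gives $\Gamma_S\cup e$ and $f$, with $f(e)$ some reduced path. Among all such choices take $f(e)$ shortest, and suppose that it is non-trivial.

Neither end of $e$ can be folded with an edge of $\Gamma_S$, since sliding the end along that edge would shorten $f(e)$. So $f$ is an immersion, unless $e$ is a loop and $f(e)=\rho\sigma\bar\rho$ with $\rho$ non-trivial and $\sigma$ cyclically reduced. In that case, folding $\rho$ gives an immersed graph with more than one vertex. But an immersion onto a rose which is a homotopy equivalence is an isomorphism. So this case does not arise, $f$ is an isomorphism, and $f(e)$ is an edge.
\end{proof}

\begin{defn-rem}\label{standard}
Let $G_0$ be the graph $\Gamma_S\cup e$, with $e$ contracted if $f(e)$ is a vertex. A fold path from $G_0$ to $R'$ is called a \emph{standard path} from $S$ to $R'$. One has $d(S,G_0)\leq1$. Immersed paths in $\Gamma_S$ map to legal paths in every $G_t$, and every branch of $G_0$ of length $\geq2$ is an immersed path in $\Gamma_S$.
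\end{defn-rem}

\begin{lem}\label{short}
Let $g\neq1$ have translation length at most $n$ in the vertex $S$ of $\FS$. Let $w$ be a segment of the axis of $g$ in $\wt R$ which is not longer than one period. Then $w$ is a concatenation of at most $2n+1$ words, each of which is a letter or is carried by $S$.
\end{lem}

\begin{proof}
If $g$ is elliptic, then $S$ carries $w$. Otherwise $g$ is represented by a loop in $\Gamma_S\cup e$ which crosses $e$ at most $n$ times. So $g$ is conjugate to a product of at most $2n$ reduced words of the two stated kinds. What is left of each factor after cyclic reduction is a subword of it.
\end{proof}

\subsection{Two cancellation bounds}

Both of the following are variants of bounded cancellation \cite{Co,BFH1}.

\begin{lem}\label{bbt}
Let $(G_t)$ be a fold path to $R'$, and let $y$ be a petal of $R'$. Call an edge a \emph{$y$-edge} if it maps to $y$, and let $n_t$ be the number of $y$-edges of $G_t$. Let $\beta$ be a line in $\wt R'$ without $y$-edges, and let $\beta_t\subset\wt G_t$ be the line with the same ends. Then any legal subpath of $\beta_t$ has at most $2n_t$ $y$-edges.
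\end{lem}

\begin{proof}
Measure distances by counting $y$-edges only. The maps $p_s$ do not increase these distances. An edge of $p_s(\beta_s)$ outside $\beta_{s+1}$ is crossed twice by the path $p_s(\beta_s)$. So it is the image of a folded pair, and the two crossings are consecutive. Hence every such edge touches $\beta_{s+1}$, and $p_s(\beta_s)$ lies within $n_s-n_{s+1}$ of $\beta_{s+1}$. Summing over $s\geq t$, the image of $\beta_t$ in $\wt R'$ lies within $n_t$ of $\beta$, which has diameter $0$. Since legal paths embed in $\wt R'$, the claim follows.
\end{proof}

\begin{lem}\label{overlap}
Let $A$ be a proper free factor which carries $w$, and let $n$ be the number of edges of $\Gamma_A$. If $|u|>2n$, then $\Ret(u,w)$ is conjugate into $A$. In particular $u\prec w$ implies $|u|\leq 2n$.
\end{lem}

\begin{proof}
We first show that $\diam(\wt R_A\cap g\wt R_A)\leq2n$ for $g\notin A$, where $\diam\,\emptyset=0$. Attach to $\Gamma_A$ loops which spell a basis of a complement. This gives a marked graph $G_0$, which we fold to $R$. Let $Y_t\subset\wt G_t$ be the image of the $A$-invariant lift of $\Gamma_A$; it maps isomorphically onto $\wt R_A$. Let $I_t=Y_t\cap gY_t$, so that $I_0=\emptyset$, and let $n_t$ be the number of edges in the image of $\Gamma_A$ in $G_t$.

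An edge of $I_{t+1}$ which is not in $p_t(I_t)$ is the image of distinct edges of $Y_t$ and of $gY_t$. These share a vertex, which lies in $I_t$. Moreover both project into the image of $\Gamma_A$, so that $n_{t+1}=n_t-1$. Thus in all cases $\diam\, I_{t+1}\leq\diam\, I_t+2(n_t-n_{t+1})$, and the bound follows.

Now we may assume $u\subset w\subset\wt R_A$. As $|u|>2n$, the inclusion $u\subset h\wt R_A$ implies $h\in A$. If $u\cup gu\subset hw$, we get $h\in A$ and $g^{-1}h\in A$, and so $g\in A$.
\end{proof}

\subsection{Recurrent filling laminations}

An infinite chain $w_0\prec w_1\prec\cdots$ \emph{generates} $L$ if $\cL(L)$ consists of the words which occur in some $w_k$.

\begin{prop}\label{chains}
Every infinite chain generates a recurrent filling lamination, and every recurrent filling lamination is generated by an infinite chain.
\end{prop}

\begin{proof}
In a chain, $w_{k+2}$ contains four edge-disjoint translates of $w_k$. So we can translate the segments to arrange $w_0\subset w_2\subset w_4\subset\cdots$, where $w_{k+2}$ contains a further translate of $w_k$ on each side of $w_k$. The union is a line in each of whose rays every $w_k$ occurs. The smallest lamination containing this line is recurrent and is generated by the chain. It fills by Lemma \ref{overlap}, since $|w_k|\to\infty$.

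Conversely, let $L$ be recurrent and filling, let $\ell$ be a leaf as in (E2), and let $u\subset\ell$ be a segment. As a segment $w$ grows to exhaust $\ell$, the smallest free factor containing $\Ret(u,w)$ increases, so it is eventually equal to some $A$. This $A$ contains every $g$ with $gu\subset\ell$, and these translates accumulate on both ends of $\ell$. Hence $\ell\subset\wt R_A$, so $A$ carries $L$, and $A=F$. Thus $u\prec w$ for all large enough $w\subset\ell$, and we can exhaust $\ell$ by a chain.
\end{proof}

\section{Steps 1 and 2}\label{steps12}

In this section we bound Gromov products in $\cC(w)$ from below. We need a notion of the length of a word in a splitting, which we define by means of $\partial F$.

Let $e$ be an edge of a minimal $F$-tree $T$, let $H,H'$ be the two half-trees it determines, and let $x\in T$ be a vertex. Since $e$ has trivial stabilizer, only finitely many edges $[g,h]$ of $\wt R$ have $gx$ and $hx$ on different sides of $e$. So along any ray of $\wt R$ the points $gx$ eventually stay on one side, and this gives a partition $\partial F=\partial H\sqcup\partial H'$. For the same reason the partition does not depend on $x$. It is equivariant, it does not change when other edge orbits are collapsed, and for $T=\wt G$ it is the obvious one.

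\begin{defn-rem}\label{cut}
The edge $e$ \emph{cuts} a segment $w\subset\wt R$ if this partition separates the two ends of every line that contains $w$.

\smallskip\noindent
(a) If $e$ cuts $u$ and $u\subset w$, then $e$ cuts $w$.

\smallskip\noindent
(b) If $e_1$ and $e_2$ cut $w$, then so does every edge between them. Indeed, let $H_1,H_2$ be their half-trees which face away from each other. Then $\partial H_1$ and $\partial H_2$ are disjoint, so each line through $w$ has one end in each.
\end{defn-rem}

\begin{lem}\label{cut-adjacent}
Let $T,T'$ be adjacent vertices of $\FS$, and let $u\prec w$. If some edge of $T$ cuts $u$, then some edge of $T'$ cuts $w$.
\end{lem}

\begin{proof}
We work in the common refinement. Let $e$ be a $T$-edge which cuts $u$, and let $x$ be the vertex of $T'$ to which it is collapsed. Suppose that no $T'$-edge cuts $w$; then none cuts a translate of $w$. If $u\cup gu\subset hw$, then $e$ and $ge$ both cut $hw$. By \ref{cut} (b) no $T'$-edge lies between them, so $gx=x$. Thus $\Ret(u,w)$ fixes $x$, which contradicts the fact that it fills.
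\end{proof}

\begin{prop}[Step 1]\label{step1}
If $U$ is a vertex of $\FS$ and $\lev(w)>d(o,U)+q$, then more than $6N$ edges of $U$ cut $w$.
\end{prop}

\begin{proof}
Take a chain $u_0\prec\dots\prec u_k\prec_qw$ with $k=d(o,U)+1$. Any edge of $u_0$ cuts $u_0$, and its orbit defines a vertex in $\pi(\wt R)$, at distance at most $k$ from $U$. By Lemma \ref{cut-adjacent} and induction, some edge $e$ of $U$ cuts $u_k$. There are at least $2^q>6N$ elements $g$ with $gu_k\subset w$. The edges $ge$ are distinct, and they all cut $w$.
\end{proof}

\begin{prop}[Step 2]\label{step2}
There is a constant $c_1$ such that all $S,T\in\cC(w)$ satisfy $(S|T)\geq\lev(w)-c_1$.
\end{prop}

\begin{proof}
Choose lines $\alpha$ and $\beta$ through $w$ with ends in $\partial A$ and $\partial B$ respectively, where $A$ is a vertex stabilizer of $S$ and $B$ is one of $T$. Extend a basis of $B$ to a basis of $F$, either by a basis of an adjacent vertex group or by a stable letter. The rose $R'$ of this basis satisfies $d(R',T)\leq1$, and the line in $\wt R'$ with the ends of $\beta$ avoids some petal $y$.

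Let $(G_t)$ be a standard path from $S$ to $R'$, and let $\alpha_t,\beta_t\subset\wt G_t$ be the lines with the ends of $\alpha,\beta$. Then $\alpha_t$ is legal. By Lemma \ref{bbt}, the intersection $\alpha_t\cap\beta_t$ has at most $2n_t$ $y$-edges. Some branch $E$ of $G_t$ has at least $n_t/(3N)>0$ $y$-edges, so $\alpha_t\cap\beta_t$ contains at most $6N$ lifts of $E$.

Let $U_t\in\pi(G_t)$ be the splitting whose edges are the lifts of $E$. A lift which cuts $w$ lies on both $\alpha_t$ and $\beta_t$. Hence Step 1 gives $d(o,U_t)\geq\lev(w)-q$ for every $t$. By Theorem \ref{quasigeodesic} we get $d(o,[S,T])\geq\lev(w)-q-\kappa-1$, and we conclude by (H1).
\end{proof}

\section{Steps 3 and 4}\label{steps34}

We now prove a converse: progress in $\FS$ along a fold path forces return groups to fill. The tool is a way to produce a splitting from a free factor which contains all returns.

Let $A$ be a proper free factor. A \emph{colouring} of an $F$-tree $S$ is an equivariant map $\lambda$ from its set of edges to $F/A$. A \emph{patch} is a maximal connected union of edges of one colour. Distinct patches may share a vertex, and we pull them apart as follows.

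Choose an $F$-tree $Z$ with a vertex whose stabilizer is $A$, and identify $F/A$ with the orbit of this vertex. Take a copy $\{v\}\times Z$ for each vertex $v$ of $S$, and call its edges \emph{vertical}. For each edge $e=[v,v']$ of $S$, add a \emph{horizontal} edge from $(v,\lambda(e))$ to $(v',\lambda(e))$. With the diagonal action this gives an $F$-tree $\wh S$, and collapsing its vertical edges gives $S$.

The components of the union of the horizontal edges are disjoint copies of the patches of $S$. Collapsing them gives a tree $S^*$ which maps equivariantly to $Z$. So $S^*$ has no global fixed point, and it is an $F$-tree. In particular, \emph{the stabilizer of a patch is a proper free factor}.

\begin{lem}\label{patches}
Let $f:S\to T$ be an equivariant surjection of coloured $F$-trees which sends edges to edges and preserves colours. If $f$ induces a bijection on the sets of patches, then $d(S,T)\leq2$.
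\end{lem}

\begin{proof}
Let $\wh S'$ be the quotient of $\wh S$ in which the copy of each patch $P$ is replaced, by means of $f$, with the tree $f(P)$. These trees are disjoint in $\wh S'$, and collapsing them gives $S^*$. So $\wh S'$ is a tree. Its horizontal edges map equivariantly to edges of $T$, so it is an $F$-tree.

Collapsing the vertical edges of $\wh S'$ gives a tree $S'$ with an equivariant surjection to $T$. By hypothesis, two edges of $S$ with the same image lie in the same patch. Hence $S'\to T$ is bijective on edges, and so it is an isomorphism. Thus $\pi(\wh S)$ contains $\pi(S)\cup\pi(S^*)$, while $\pi(\wh S')$ contains $\pi(T)\cup\pi(S^*)$.
\end{proof}

A \emph{branch} of $\wt G_t$ is a lift of a branch of $G_t$. It embeds in all later trees of a fold path.

\begin{prop}[Step 3]\label{step3}
There is a constant $D$ with the following property. Let $s<t$ be indices on a fold path with $d(G_s,G_t)\geq D$, and let $E$ be a branch of $\wt G_t$. Then the elements $g$ for which $E\cup gE$ lies in the image of some branch of $\wt G_s$ generate a filling subgroup.
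\end{prop}

\begin{proof}
Suppose that all these elements lie in a proper free factor $A$. We bound $d(G_s,G_t)$. Choose an edge $y\subset E$, and give $gy$ the colour $gA$. For $s\leq r\leq t$, let $S_r$ be obtained from $\wt G_r$ by collapsing all edges that do not map to a translate of $y$, and pull the colouring back to $S_r$. The folds induce colour preserving surjections $S_r\to S_{r+1}$ which send edges to edges.

Let $E'$ be a branch of $\wt G_s$. If its image contains $gE$ and $hE$, then $g^{-1}h\in A$, so $gy$ and $hy$ have the same colour. If the image contains $gy$, then it contains all of $gE$, except possibly for the first and the last such edge. Hence the edges of $E'$ which survive in $S_s$ belong to at most three patches. So $S_s$ has at most $9N$ orbits of patches.

Let $a_r$ be the number of orbits of patches of $S_r$, and let $b_r$ be the sum of the ranks of their stabilizers, one for each orbit. The map $S_r\to S_{r+1}$ induces an equivariant surjection on patches. Thus $1\leq a_r\leq9N$ and $0\leq b_r<9N^2$. If this surjection is not injective, then either $a_{r+1}<a_r$, or else $a_{r+1}=a_r$ and some stabilizer grows. In the second case $b_{r+1}>b_r$, because the stabilizers are free factors. So injectivity fails for at most $M=81N^3$ values of $r$.

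These values divide $\{s,\dots,t\}$ into at most $M+1$ intervals. By Lemma \ref{patches}, the graphs at the two ends of each interval are at distance at most $4$. Together with \eqref{onefold} this gives $d(G_s,G_t)\leq 5M+4$, so we can take $D=5M+5$.
\end{proof}

In Step 3 the returns come from many branches. In order to obtain a chain we have to find them in a single one.

\begin{prop}[Step 4]\label{step4}
There is a constant $c_2$ such that, for $k\geq1$, every vertex $T$ with $d(o,T)\geq c_2k$ carries a word of level at least $k$.
\end{prop}

\begin{proof}
Put $c_2=ND+3$, and let $(G_t)$ be a standard path from $T$ to $R$. Let $t_0=0$, and let $t_{i+1}$ be the first index after $t_i$ with $d(G_{t_i},G_{t_{i+1}})\geq D$, as long as there is one. If $t_n$ is the last of these, then \eqref{onefold} gives $d(o,T)\leq(n+1)D+2$. Hence $n\geq Nk$.

Let $\cB_i$ be the set of branches of $\wt G_{t_i}$. For $i<j$, $E\in\cB_i$ and $E_*\in\cB_j$, write $E_*\sqsubset E$ if the image of $E$ contains $E_*$. This relation is transitive. Let $H(E_*,E)$ be generated by all $g$ such that $E_*\sqsubset hE$ and $gE_*\sqsubset hE$ for some $h\in F$. This group does not change if $E$ is translated.

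\smallskip\noindent
{\em Claim.} For $N\leq j\leq n$ and $E_*\in\cB_j$ there is $E\in\cB_{j-N}$ such that $H(E_*,E)$ fills.

\smallskip
For $i<j$ and $E\in\cB_i$, let $A(E)$ be the smallest free factor containing $H(E_*,E)$. Let $r_i$ be the maximal rank of $A(E)$ for $E\in\cB_i$. By Step 3 we have $r_{j-1}\geq1$. So it suffices to show, for $0<i<j$, that $r_i\geq1$ implies $r_{i-1}\geq\min(r_i+1,N)$.

Let $E\in\cB_i$ realize $r_i$, and translate it so that $E_*\sqsubset E$. For any $E'\in\cB_{i-1}$ with $E\sqsubset E'$, transitivity shows that $H(E_*,E')$ contains both $H(E_*,E)$ and $H(E,E')$. By Step 3, the groups $H(E,E')$ for all such $E'$ together generate a filling subgroup. In particular such $E'$ exist, and $r_{i-1}\geq r_i$. If $A(E)\neq F$, then some $H(E,E')$ is not contained in $A(E)$, so that $A(E')$ is strictly larger than $A(E)$. This proves the Claim.

\smallskip
Let $E_*$ and $E$ be as in the Claim, with images $u$ and $w$ in $\wt R$. Then $H(E_*,E)\subset\Ret(u,w)$. Distinct translates of $E_*$ in the image of $E$ are edge-disjoint, and they stay so in $\wt R$ since $E$ embeds. Hence $u\prec w$. Starting at $j=Nk$ and applying the Claim $k$ times, we find a branch of $G_0$ whose word has level at least $k$. It has length $\geq2$, so $T$ carries it by \ref{standard}.
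\end{proof}

\section{Steps 5 -- 7}\label{steps57}

We first show that a core graph which carries a word displays all words that lie far enough below it in a chain.

\begin{lem}\label{display}
There is a constant $c_3$ such that, if a proper free factor $A$ carries $w$ and $u\prec_{c_3}w$, then $\Gamma_A$ displays $u$.
\end{lem}

\begin{proof}
Put $c_3=(3N+1)(2q+1)$, and let $u=u_0\prec\dots\prec u_{c_3}=w$. Since $\Gamma_A$ has at most $3N$ branches, there is an index $i$ such that every branch is either \emph{short}, of length $<|u_i|$, or else has length $\geq|u_{i+2q+1}|$. Let $\Gamma'$ be the union of all immersed loops made of short branches. It has fewer than $3N|u_i|$ edges, and each of its components is the core graph of a proper free factor.

Consider an immersed path in $\Gamma_A$ which reads $u_{i+2q+1}$. Apart from an initial and a terminal piece, each contained in one branch, it consists of whole short branches. This middle part is made of at most two embedded arcs and one subpath in $\Gamma'$. So the whole path is a concatenation of at most $6N+3$ pieces, each of which lies along one branch or in $\Gamma'$. By Lemma \ref{pieces}, the word $u_{i+q+1}$ occurs in one of the pieces. If this piece were in $\Gamma'$, then Lemma \ref{overlap} would give
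$$2^q|u_i|\leq|u_{i+q}|\leq 6N|u_i| ,$$
contrary to the choice of $q$. Hence $u_{i+q+1}$, and with it $u$, is displayed.
\end{proof}

Put $c_4=c_3+q$.

\begin{prop}[Step 5]\label{step5}
Let $u\prec_{c_4}w$ and $T\in\cC(w)$.

\smallskip\noindent
(1) Every marked graph $G$ over $R$ with $T\in\pi(G)$ displays $u$.

\smallskip\noindent
(2) Every vertex $T'$ adjacent to $T$ carries $u$.
\end{prop}

\begin{proof}
Let $A$ be a vertex stabilizer of $T$ which carries $w$. Suppose that $K$ is a connected graph with at most $5N$ edges, and that $f:K\to R$ sends edges to reduced, possibly trivial, edge paths and $\pi_1K$ onto a conjugate of $A$. We claim that $u$ occurs in an edge image of length $\geq2$. Indeed, the lift of $f$ to $\wt R/A$ is surjective on $\pi_1$, so its image contains $\Gamma_A$. Each lifted edge image meets $\Gamma_A$ in at most one subpath. So the claim follows from Lemmas \ref{display} and \ref{cover}.

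\smallskip\noindent
(1) Remove from $G$ the open branch which defines $T$. Let $K$ be the component that represents $A$, with the branches of $G$ as edges.

\smallskip\noindent
(2) In the common refinement of $T$ and $T'$, let $Y$ be the preimage of the vertex of $T$ fixed by $A$. The subtree $Y$ embeds in $T'$, and $Y/A$ has at most one edge. By Bass--Serre theory, $A$ has a basis whose elements move some fixed vertex of $Y$ a distance at most $2$. In the graph $\Gamma_{T'}\cup e$ of Lemma \ref{model}, these elements are represented by loops at a common vertex, each of which crosses $e$ at most twice. Each loop is therefore a concatenation of at most five paths, which are immersed in $\Gamma_{T'}$ or equal to $e^{\pm1}$. Let $K$ be a rose for $A$, subdivided accordingly. An edge image of length $\geq2$ is then carried by $T'$.
\end{proof}

By induction, $u\prec_{kc_4}w$ implies that $\cC(u)$ contains the $k$-neighborhood of $\cC(w)$. The next step shows that $\cC(u)$ also contains everything which lies behind $\cC(w)$, as seen from $o$, and it locates a point at which one enters this region.

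\begin{prop}[Step 6]\label{step6}
Put $c_5=q+(2\kappa+\delta+1)c_4$ and $c_6=q+c_4$.

\smallskip\noindent
(1) If $u\prec_{c_5}w$ and $[o,T]$ passes within $\kappa+\delta$ of $\cC(w)$, then $T\in\cC(u)$.

\smallskip\noindent
(2) If $v\prec_{c_6}w$ and $T\in\cC(w)$, then any standard path from $T$ to $R$ contains a graph $G$ which is covered by a legal path that reads $w$, and which satisfies $\pi(G)\subset\cC(v)$.
\end{prop}

\begin{proof}
Let $(G_t)$ be a standard path from $T$ to $R$.

\smallskip\noindent
(1) Write $u\prec_qu_1\prec_{c_4}u_2\prec_{(2\kappa+\delta)c_4}w$. By Theorem \ref{quasigeodesic}, some vertex in some $\pi(G_t)$ lies within $2\kappa+\delta$ of $\cC(w)$. By Step 5 it carries $u_2$, and $G_t$ displays $u_1$. Now $G_t$ is covered by the images of the branches of $G_0$. By Lemma \ref{cover}, the word $u$ occurs along a branch of $G_0$ of length $\geq2$, so $T$ carries it.

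\smallskip\noindent
(2) Write $v\prec_{c_4}v_1\prec_qw$. Choose an immersed path in $\Gamma_T$ which reads $w$, and let $\gamma_t$ be its image in $G_t$. By Lemma \ref{overlap} no proper subrose of $R$ carries $w$. So there is a first index $t$ for which $\gamma_t$ covers $G_t$, and we put $G=G_t$. By Step 5 (2), it suffices to find a vertex $U\in\cC(v_1)$ with $d(U,G)\leq1$. If $t=0$, we take $U=T$.

If $t>0$, then $\gamma_{t-1}$ misses some edge $y$ of $G_{t-1}$. Let $U\in\pi(G_{t-1})$ be obtained by collapsing all other edges. An immersed path in $\Gamma_T$ extends to an immersed loop. Hence there is a loop $\gamma_{t-1}\eta$ in $G_{t-1}$ whose image in $R$ is cyclically reduced, and we take $\eta$ as short as possible. Then $\eta$ crosses no edge twice in the same direction, as otherwise we could cut out a subloop without creating a new turn. So the loop represents an element of translation length at most $2$ in $U$, and $w$ lies within one period of its axis in $\wt R$. By Lemmas \ref{short} and \ref{pieces}, $U$ carries $v_1$.
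\end{proof}

Two consequences will be used. The first shows that the sets $\cC(u)$ contain neighborhoods, and the second turns an inclusion of such sets into an inclusion of words.

\begin{cor}\label{consequences}
(1) If $u\prec_{c_5+c_6}w$, $S\in\cC(w)$ and $(S|T)\geq|w|+\kappa$, then $T\in\cC(u)$.

\smallskip\noindent
(2) Let $u\prec_{c_6}w$ and $v'\prec_{c_6}w'$. If $\cC(w')\neq\emptyset$ and $\cC(v')\subset\cC(w)$, then $u\leq w'$.
\end{cor}

\begin{proof}
(1) Write $u\prec_{c_5}v\prec_{c_6}w$, and apply Step 6 (2) to $S$. The resulting graph $G$ has at most $|w|$ edges, so $d(o,G)\leq|w|$ by \eqref{onefold}. By Theorem \ref{quasigeodesic}, some $U\in[o,S]$ with $d(o,U)\leq|w|+\kappa$ lies within $\kappa$ of $\pi(G)\subset\cC(v)$. Now use (H2) and Step 6 (1).

\smallskip\noindent
(2) Step 6 (2) gives a graph $G$ which is covered by a legal path that reads $w'$, with $\pi(G)\subset\cC(v')\subset\cC(w)$. Write $u\prec_qu_1\prec_{c_4}w$. By Step 5 (1) the graph $G$ displays $u_1$, and Lemma \ref{cover} gives $u\leq w'$.
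\end{proof}

Step 7 is the passage to the boundary. We call a word $w$ \emph{stable at} $x\in\FSbar$ if $\cC(w)$ contains all vertices of some neighborhood of $x$. Any word which occurs in a stable word is stable.

\begin{lem}\label{stable}
If $x,y\in\FSbar$ satisfy $(x|y)\geq c_2(k+c_5)+\delta$, then some word of level at least $k$ is stable at both $x$ and $y$.
\end{lem}

\begin{proof}
Apply (H3) with $r=c_2(k+c_5)$, and let $U\in[o,S]$ be at distance $r$ from $o$. By Step 4, $U$ carries a word $w$ of level at least $k+c_5$. Take $u\prec_{c_5}w$ with $\lev(u)\geq k$. For every vertex $T$ in the two neighborhoods, $[o,T]$ passes within $\delta$ of $U$ by (H2). So $T\in\cC(u)$ by Step 6 (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\em The map $\Theta$ and the convergence criterion.}
Let $L\in\EL$ be generated by $w_0\prec w_1\prec\cdots$, see Proposition \ref{chains}. The sets $\cC(w_k)$ decrease, they are non-empty by Remark \ref{tame}, and $\lev(w_k)\geq k$. By Step 2 they converge to a point $\Theta(L)\in\partial\FS$, in the following sense:
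\begin{enumerate}
\item[(a)] Every neighborhood of $\Theta(L)$ contains $\cC(w_k)$ for large $k$.
\end{enumerate}
Given $u\in\cL(L)$, choose $w\in\cL(L)$ with $u\prec_{c_5+c_6}w$. The set $\cC(w)$ contains vertices arbitrarily close to $\Theta(L)$, so Corollary \ref{consequences} (1) gives:
\begin{enumerate}
\item[(b)] Every $u\in\cL(L)$ is stable at $\Theta(L)$.
\end{enumerate}
Together, (a) and (b) say that $T_n\to\Theta(L)$ if and only if $L^2(T_n)\rightsquigarrow L$. This criterion refers neither to the chain nor to the basis. Hence $\Theta$ is well defined and equivariant.

There is a partial converse to (b):
\begin{enumerate}
\item[(c)] If $w$ is stable at $\Theta(L)$ and $u\prec_{c_6}w$, then $u\in\cL(L)$.
\end{enumerate}
Indeed, by (a) we have $\cC(w_k)\subset\cC(w)$ for some $k$, and then $u\leq w_{k+c_6}$ by Corollary \ref{consequences} (2).

\smallskip\noindent
{\em $\Theta$ is an embedding.}
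If $L'\in O(w_k)$, then $\Theta(L')$ lies in the closure of $\cC(w_k)$ by (b). So (a) shows that $\Theta$ is continuous at $L$.

Conversely, let $u\in\cL(L)$, and choose $w\in\cL(L)$ with $u\prec_{c_6}w$. By (b), $w$ is stable at all points of an open neighborhood $V$ of $\Theta(L)$. By (c), we have $\Theta^{-1}(V)\subset O(u)$. In particular $\Theta(L')=\Theta(L)$ implies $\cL(L)\subset\cL(L')$, and hence $L=L'$ by symmetry. The same inclusion shows that $\Theta^{-1}$ is continuous on the image of $\Theta$.

\smallskip\noindent
{\em $\Theta$ is surjective.}
Let $\xi\in\partial\FS$, and let ``stable'' mean stable at $\xi$. By Lemma \ref{stable} there are stable words of arbitrarily high level. By Step 2, any given neighborhood of $\xi$ contains $\cC(z)$ for every stable word $z$ of high enough level. So we can choose inductively stable words
$$z_k\ \prec_{c_6}\ v_k\ \prec\ u_k\ \prec_{c_6}\ w_k\qquad\text{with}\qquad\cC(z_{k+1})\subset\cC(w_k).$$
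Corollary \ref{consequences} (2) gives $u_k\leq v_{k+1}$, and therefore $u_k\prec u_{k+1}$. By Proposition \ref{chains} the chain $(u_k)$ generates a recurrent filling lamination $L$. All words of $\cL(L)$ are stable. Thus $L$ satisfies (E1) by Remark \ref{tame}, and any sequence $T_n\to\xi$ satisfies $L^2(T_n)\rightsquigarrow L$. Hence $\Theta(L)=\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
A word in $\cL(L_x)\cap\cL(L_y)$ is stable at $x$ and at $y$, by definition for vertices and by (b) for boundary points. So the left inequality follows from Step 2.

If $(x|y)\geq c_2(k+c_6+c_5)+\delta$, then Lemma \ref{stable} gives a word $w$ of level at least $k+c_6$ which is stable at $x$ and $y$. Take $u\prec_{c_6}w$ of level at least $k$. Then $u\in\cL(L_x)\cap\cL(L_y)$, by definition for vertices and by (c) for boundary points. This proves the right inequality.
\end{proof}

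\begin{proof}[Proof of Corollary \ref{structure} (1)]
Let $L\in\EL$ be generated by $(w_k)$, and let $L'$ be a proper sublamination. Choose $u\prec_{c_4}v\prec_{c_6}w$ in $\cL(L)$ with $u\notin\cL(L')$. For each large $k$, apply Step 6 (2) to $v$, $w$ and some $T\in\cC(w_k)\subset\cC(w)$. We obtain a marked graph with at most $|w|$ edges, in which $w_k$ is read along a legal path, and which displays $u$ by Step 5 (1).

There are only finitely many such graphs over $R$, so a single one, $G$, serves for infinitely many $k$. By compactness, every leaf of $L$ is read along a legal line in $G$. The leaves of $L'$ cannot cross the branch which displays $u$. So $L'\subset L^2(U)$ for the splitting $U$ defined by this branch.
\end{proof}

\section{Discussion}\label{discussion}

We first locate the classical laminations in $\EL$. Recall from \cite[\S3.1]{BFH2} that an \emph{attracting lamination} $\Lambda$ of $\varphi\in\Out(F)$ is the closure of a birecurrent non-periodic line $\ell$ with the following property. In the space of lines modulo $F$ and the flip, $\ell$ has an open neighborhood $V$ such that, for some $k\geq1$, the sets $\varphi^{kn}(V)$ decrease and form a neighborhood basis of $\ell$.

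\begin{prop}\label{attracting}
A filling attracting lamination $\Lambda$ of $\varphi$ is an ending lamination, and $\varphi^nT\to\Theta(\Lambda)$ for every vertex $T$ of $\FS$.
\end{prop}

\begin{proof}
Choose $g$ with axis in $V$. Each $w\in\cL(\Lambda)$ occurs on the axis of $\varphi^{kn}(g)$ for large $n$. As $\ell$ is not periodic, the periods of these axes tend to infinity. The translation length $m$ of $\varphi^{kn}(g)$ in $\varphi^{kn}T$ does not depend on $n$.

Given $u\in\cL(\Lambda)$ with $|u|\geq2$, choose $w\in\cL(\Lambda)$ with $2m+1$ edge-disjoint copies of $u$. By Lemma \ref{short}, $\varphi^{kn}T$ carries $u$ for large $n$. This proves (E1), and $\varphi^{kn}T\to\Theta(\Lambda)$ by Theorem \ref{main}. The same applies to $\varphi T,\dots,\varphi^{k-1}T$.
\end{proof}

Thus $\Theta$ extends the correspondence of \cite[Theorem 1.2]{HM2} to the whole boundary. For an atoroidal fully irreducible $\varphi$, the ending lamination of $\lim\varphi^{-n}T$ is the attracting lamination of $\varphi^{-1}$. By \cite{KL}, its diagonal closure equals both the dual lamination of the forward limit tree of $\varphi$ and the diagonal closure of the support of the backward limit current.

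\smallskip

For general boundary points this link with currents breaks down. The example below is a two-strata automorphism of the kind considered in \cite[\S7]{KL}.

\begin{example}\label{currents}
Let $\varphi$ be the automorphism of $F_4=\langle a,b,c,d\rangle$ given by
$$a\mapsto aba,\qquad b\mapsto ab,\qquad c\mapsto cad,\qquad d\mapsto c .$$
The growth rate of the top stratum $\{c,d\}$ is the golden ratio $\theta$, and that of the bottom stratum $\{a,b\}$ is $\theta^2$. Let $\Lambda$ be the attracting lamination of the top stratum. Its language consists of the words which occur in some $\varphi^n(c)$.

\smallskip\noindent
(1) The lamination $\Lambda$ fills. Indeed, $\varphi^2(c)=cadabac$, so $\varphi^n(ab)$ and $\varphi^n(cadaba)$ are return words to $\varphi^n(a)$ and $\varphi^n(c)$ respectively. By Lemma \ref{overlap}, a proper free factor which carries $\Lambda$ would contain conjugates of these words for all large $n$. But their homology classes span $\mathbb Q^4$, since neither diagonal block of the transition matrix has a rational eigenvector. Hence $\Lambda\in\mathcal{EL}_4$. It is not minimal, as it contains the attracting lamination of the bottom stratum.

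\smallskip\noindent
(2) For each basis element $x$, the proportion of the letters $c,d$ in $\varphi^n(x)$ tends to $0$. For every $n$, each word of $\cL(\Lambda)$ occurs in a concatenation of such blocks $\varphi^n(x)$. So the proportion of $c^{\pm1},d^{\pm1}$ tends to $0$ uniformly in long words of $\cL(\Lambda)$. Hence any current (i.e. invariant locally finite measure on $\partial^2F$) with support in $\Lambda$ gives weight $0$ to $c$ and $d$, and its support is carried by $\langle a,b\rangle$.

\smallskip\noindent
(3) Let $\tau$ invert $c$ and fix $a,b,d$. By (2), $\tau$ fixes all currents supported in $\Lambda$, so $\Lambda$ and $\tau\Lambda$ carry the same currents. But $c^{-1}a\in\cL(\tau\Lambda)$, while every word of $\cL(\Lambda)$ is positive up to inversion. So $\Theta(\Lambda)$ and $\Theta(\tau\Lambda)$ are distinct points of the boundary.
\end{example}

Two questions are left open here. The first is to characterize, in terms of their languages, the ending laminations which give points in the boundary of the cyclic splitting complex. The second is whether the structure theorem of \cite{KL} persists: can the diagonal closure of an arbitrary ending lamination be obtained from it by a finite procedure?

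\end{document}
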